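\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lm}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{pr}[theorem]{Proposition}
\newcommand{\g}{\mathsf{g}}
\newcommand{\h}{\mathsf{h}}
\newcommand{\s}{\mathsf{s}}
\newcommand{\n}{\mathsf{n}}
\newcommand{\pp}{\mathsf{p}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\G}{\mathfrak{g}}
\newcommand{\f}{\mathfrak{f}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\osp}{\mathfrak{osp}}
\newcommand{\pe}{\mathfrak{pe}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Der}{\operatorname{Der}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
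\newcommand{\ep}{\epsilon}

\begin{document}

\title{Simple Lie superalgebras and simple group superschemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the finite-dimensional simple Lie superalgebras over an algebraically closed field whose characteristic exceeds an absolute constant. Each of them is classical, or belongs to one of eight series of Cartan type, or is a modular analogue of one of finitely many simple linearly compact complex Lie superalgebras. This proves the super Kostrikin-Shafarevich conjecture for all but finitely many primes, at the level of the local part of the associated graded superalgebra. As applications, we describe the simple algebraic group superschemes, and we show in every odd characteristic that an algebraic group superscheme $\mathbb{G}$ is solvable if and only if $\mathbb{G}_{ev}$ is.
\end{abstract}
\maketitle

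\section*{Introduction}

The aim of this paper is to find the simple objects among algebraic group superschemes in positive characteristic. Masuoka and Zubkov proved in \cite{maszub} that algebraic group superschemes, affine or not, are equivalent to Harish-Chandra pairs. It follows that in characteristic $p>2$ each of them is an extension of an ordinary group scheme by its Frobenius kernel. The noncommutative composition factors of this kernel are given by finite-dimensional simple Lie superalgebras. So one is led to classify the latter.

In characteristic zero this was done by Kac \cite{kac1}. For Lie algebras in characteristic $p>5$, the answer conjectured by Kostrikin and Shafarevich was established by Block, Wilson, Strade and Premet (see \cite{premstr, str}). The \emph{super Kostrikin-Shafarevich conjecture} (see \cite{bl} and \cite[Conjecture 1]{leites}) predicts the same picture for Lie superalgebras: if $p>5$, then every simple one comes from a simple complex Lie superalgebra, finite-dimensional or vectorial, by reducing modulo $p$, passing to a simple subquotient, and deforming. The superalgebras with a Cartan matrix were classified in \cite{bgl}. For the others only a conjectural list has been available (see \cite[1.4]{bgll}). Related results are the classification of simple Jordan superalgebras in \cite{marzel}, and the study of smooth supergroups with small even parts in \cite{bz, zub}.

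Our main result is Theorem \ref{main}. It states that there is a number $p_0$ such that, for $p>p_0$, every finite-dimensional simple Lie superalgebra $L$ with nonzero odd part is of one of three kinds. Either $L$ is one of the classical superalgebras $\mathfrak{psl}$, $\osp$, $\mathfrak{spe}$, $\mathfrak{psq}$, or $L$ is of one of the Cartan types $W$, $S$, $H$, $K$, $HO$, $SHO$, $KO$, $SKO$, or $L$ is a modular analogue of a member of a fixed finite set of simple linearly compact complex Lie superalgebras. The point is that $p_0$ does not depend on $L$: the dimension and the rank of $L$ may be arbitrarily large compared with $p$.

Let us say exactly how much of the conjecture this proves. The analogues of finite-dimensional complex superalgebras are determined up to isomorphism. In the vectorial cases we find a filtration of $L$ and determine the negative part and the first component of $\gr L$, so that $\gr L$ lies between the subalgebra generated by them and their Cartan prolongation. We do not enumerate the intermediate graded subalgebras, which depend on the heights of divided powers, nor their filtered deformations. The number $p_0$ is not computed.

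As in \cite{kac1}, we start with an irreducible quotient $V$ of the $L_{\bar 0}$-module $L_{\bar 1}$. Either $V=L_{\bar 1}$, or the image of $L_{\bar 0}$ in $\gl(V)$ has a nonzero skew prolongation (see \cite{gal} for such linear algebras over $\mathbb{C}$). In characteristic $p$ this image is far from reductive, and we do not classify it. Instead, we use the identity $[[v, v], v]=0$ and the classification of simple Lie algebras to find a proper subalgebra $P$ and a non-nilpotent element of $P$ that has boundedly many nonzero eigenvalues on $L/P$. This is the main step (Theorem \ref{marked}).

If the codimension of $P$ is large, then such an element behaves like an operator of finite rank on an infinite-dimensional space. Guided by the theory of finitary Lie algebras \cite{barstr}, we show that the isotropy representation becomes the natural representation of a classical superalgebra after a change of $P$. This produces the infinite series. If the codimension is bounded, we pass to an ultraproduct. No classification in characteristic zero is used.

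The first lemmas of the proof hold for every $p>2$. They imply that Kac's criterion, by which a Lie superalgebra is solvable whenever its even part is, remains true in odd characteristic, and that the same holds for algebraic group superschemes. For affine supergroups this was shown in \cite{maszub2} when $\mathbb{G}_{ev}$ is trigonalizable, or smooth and connected.

The paper is arranged in the following way. The first section contains the notation and the results that we quote. In the second section we introduce Harish-Chandra triples, and in the third we study skew prolongations. The subalgebra $P$ is constructed in the fourth section. The fifth section deals with linear superalgebras, and in the sixth we improve the choice of $P$. The superalgebras of large rank are identified in the seventh section. The main theorem is proved in the eighth section, and the last section contains the applications.

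\section{Preliminaries}

\subsection{Conventions}

The ground field $\Bbbk$ is algebraically closed of characteristic $p>2$. Outside Section 8, all Lie superalgebras and their modules are finite-dimensional. Subalgebras, ideals and submodules of super-objects are graded by parity.

A quantity is called \emph{bounded} if it does not exceed an absolute constant, and \emph{large} if it exceeds a suitable absolute constant. Only finitely many constants occur. We assume that $p$ is large, unless stated otherwise.

For an operator $a$ on a space $M$, let $\rho(a, M)$ be the number of its nonzero eigenvalues, counted with multiplicities. It is additive in exact sequences. If a Lie algebra $\g$ acts on $V$, and $a\in\g$ kills $\eta\in V^*$ and normalizes a subspace $\h\subseteq\g$, then
\begin{equation}\label{rho}
\rho(a, \g\eta)\leq\rho(a, \h\eta)+\rho(a, \g/\h).
\end{equation}

Set $O_j=\Bbbk[x_1, \ldots, x_j]/(x_1^p, \ldots, x_j^p)$, and let $\m$ be its maximal ideal. By Block's theorem \cite{block}, a finite-dimensional Lie or associative algebra with nonzero multiplication, having no nontrivial ideals stable under a given set of derivations, is isomorphic to $S\otimes O_j$ with $S$ simple.

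\begin{lm}\label{clifford}
Let $p>2$, let $V$ be an irreducible module over a Lie superalgebra $\g$, and let $I$ be an ideal of $\g$.
\begin{enumerate}
\item All composition factors of the $I$-module $V$ are isomorphic up to parity.
\item Let $\g$ and $V$ be purely even. Let $\A\subseteq\End V$ be a unital subalgebra normalized by $\g$, which is commutative or generated by the image of $I$. Then $\A$ has no nontrivial $\g$-stable ideals, $\A\simeq\mathrm{Mat}_l\otimes O_j$, and $V$ is free over $O_j$.
\end{enumerate}
\end{lm}
\begin{proof}
If $U$ is an irreducible $I$-submodule, then the factors of the chain $U\subseteq U+\g U\subseteq\ldots$ are quotients of $(\g/I)^{\otimes i}\otimes U$. This gives (1). In (2) every proper ideal of $\A$ is nilpotent, either by (1), or because derivations kill the idempotents of a commutative algebra. A stable nilpotent ideal kills $V$, so Block's theorem applies. The Fitting ideals of $V$ over $O_j$ are $\g$-stable, hence $V$ is free.
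\end{proof}

\subsection{Weisfeiler filtrations}

Let $P$ be a maximal subalgebra of a simple Lie superalgebra $L$. Set $L_{(0)}=P$, choose an irreducible $P$-submodule $L_{(-1)}/P$ of $L/P$, and define
\[L_{(-i-1)}=L_{(-i)}+[L_{(-1)}, L_{(-i)}], \quad L_{(i)}=\{x\in L_{(i-1)}\mid [x, L_{(-1)}]\subseteq L_{(i-1)}\}\]
for $i\geq 1$. This finite filtration is called a \emph{Weisfeiler filtration} (cf. \cite{kac1, str}). In $\G=\gr L$, the component $F=\G_{-1}$ is an irreducible $\G_0$-module that generates $\G_-=\oplus_{i<0}\G_i$. Besides, $\G$ is \emph{transitive}: no nonzero element of $\G_i$, $i\geq 0$, commutes with $F$. Thus each $\G_i$ is a subquotient of a tensor product of copies of $F$ and $F^*$. In particular, an even element of $P$ that is nilpotent on $F$ is nilpotent on $L$.

\subsection{Simple Lie algebras}

For $p>5$ every simple Lie algebra $S$ is classical or of Cartan type \cite{premstr, str}. If $S$ is classical, then $S=\s/Z(\s)$, where $\s$ is the Lie algebra of a simply connected simple algebraic group. Moreover, $\dim\Der S\leq\dim S+1$, and every projective representation of $\s$ lifts to a linear one \cite{vdk}.

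If $S$ is of Cartan type in $m$ variables, then it has a standard maximal subalgebra $S_{(0)}$ of codimension $m$. Its filtration has the following properties (see \cite[Chapters 4 and 6]{str}).
\begin{enumerate}
\item[(C1)] The depth is at most two, $\dim\gr_{-2}S\leq 1$, and $\gr_{p-2}S\neq 0$.
\item[(C2)] If $m>1$, then the derived algebra $\s$ of $\gr_0S$ is $\fsl(\gr_{-1}S)$ or $\mathfrak{sp}(\gr_{-1}S)$.
\item[(C3)] Some $a\in S_{(0)}$ has at least $p$ distinct eigenvalues on $S$.
\end{enumerate}
In (C3) one takes a lift of $x_1\partial_1$ if $m=1$, and of a long coroot of $\s$ otherwise, where by a long coroot we mean the coroot of a long root. The eigenvalues of $\ad a$ are differences of those of $a$. So $a$ has at least $\sqrt p$ distinct eigenvalues in any faithful projective representation.

We also use that the absolute toral rank does not increase on passing to subquotients, and that it equals $j$ for $\Der O_j$ (see \cite{str}).

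\begin{lm}\label{few weights}
Let $\s$ be $\fsl_r$, $\mathfrak{so}_r$ or $\mathfrak{sp}_r$ with $r$ large, and let $U$ be an irreducible $\s$-module. Suppose that $\dim U\leq r^5$, or that $U$ is restricted and has at most $r^5$ distinct weights. Then there are a coroot $a\in\s$ and $0\neq\eta\in U^*$ such that $a\eta=0$ and $\rho(a, \s\eta)$ is bounded.
\end{lm}
\begin{proof}
The conjugates of a long root vector span $\s$, and each of them spans the center of a Heisenberg subalgebra of dimension at least $r-1$. So a nonzero $p$-character forces $\dim U\geq p^{(r-2)/2}$. Thus $U$ is restricted in both cases.

Let $\eta\in U^*$ be a highest vector, of restricted weight $\lambda=\sum_{i\leq n}\lambda_i\ep_i$. By Premet's theorem \cite{prem}, $U^*$ has the same set of integral weights as the irreducible module of highest weight $\lambda$ in characteristic zero. For $i\leq 7$ set $\alpha_i=\ep_i-\ep_{n+1-i}$ in type $A$, and $\alpha_i=\ep_{2i-1}+\ep_{2i}$ otherwise. Suppose that all $\langle\lambda, \alpha_i^{\vee}\rangle$ are positive. Subtracting some of these orthogonal roots from $\lambda$, we get a weight $\mu$ with $\langle\mu, \alpha_i^{\vee}\rangle\not\equiv 0\pmod p$ for all $i$.

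In type $A$ the coordinates of $\mu$ then split into two sets of size at least $7$ with no common residue. So the Weyl orbit of $\mu$ gives at least $\binom n7/n$ weights of $\s$. In the other types at least $7$ coordinates of $\mu$ are nonzero modulo $p$, and the orbit gives at least $\min\{\binom n7, 2^{n/2-1}\}$ weights. Both numbers exceed $r^5$.

Hence $\lambda_7=\lambda_{n-6}$ in type $A$, and $\lambda_{14}=0$ otherwise. Let $a$ be the coroot of $\ep_{15}-\ep_{16}$. Then $a\eta=0$, and only boundedly many roots $\beta$ satisfy $\beta(a)\neq 0$ and $\langle\lambda, \beta^{\vee}\rangle\neq 0$.
\end{proof}

\subsection{The infinite series}

Let $F$ be a superspace. We call a subalgebra $\cc\subseteq\gl(F)$ \emph{standard} if it is $\gl(F)$, or the supercentralizer $\q(F)$ of an odd operator $\theta$ with $\theta^2=-1$, or the superalgebra $\osp(F)$ or $\pe(F)$ preserving a nondegenerate even or odd form $\langle\ ,\ \rangle$. The form may be symmetric or skew, in the super sense. Set $\fs=[\cc, \cc]$. The quotients of these $\fs$ by their centers are the \emph{classical series} $\mathfrak{psl}$, $\mathfrak{psq}$, $\osp$, $\mathfrak{spe}$. The supercentralizer $\D$ of $\cc$ in $\End F$ is $\Bbbk+\Bbbk\theta$ for $\q(F)$, and $\Bbbk$ otherwise.

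Next, recall the graded superalgebras $X$ of vector fields (cf. \cite{kac2, leisch}). In all of them $X_{-1}=F$. For $W$, $S$, $H$, $HO$, $SHO$ we have $X_-=F$. For $K$, $KO$, $SKO$ the superalgebra $X_-$ is the Heisenberg superalgebra of a skew form on $F$. The form is even for $H$, $K$ and odd for $HO$, $SHO$, $KO$, $SKO$. The components $X_1\subseteq\Hom(F, \gl(F))$ are as follows.
\begin{enumerate}
\item $W_1$ consists of all quadratic vector fields, and $S_1$ of the divergence-free ones.
\item $H_1$ and $HO_1$ consist of the Hamiltonian fields of all cubic forms $f$. In $SHO_1$ one requires $\Delta f=0$, where $\Delta$ is the odd Laplacian.
\item $K_1$ and $KO_1$ consist of the contact fields of the functions $f+\tau v$, where $f$ is cubic, $v$ is linear, and $\tau$ is the contact variable. In $SKO_1$ one requires $\Delta f=bv$, where $b\in\Bbbk$ is a parameter.
\end{enumerate}
We say that a simple Lie superalgebra $L$ is \emph{of Cartan type $X$} if it has a Weisfeiler filtration with $\G_-=X_-$ and $\G_1=X_1$. Then $\G$ contains the subalgebra generated by $X_{\pm 1}$, and by transitivity it is contained in the Cartan prolongation of $X_-$, which consists of vector fields with divided power coefficients.

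\section{Harish-Chandra triples}

A \emph{Harish-Chandra triple} $(\g, Q, V)$ consists of a Lie algebra $\g$, a $\g$-module $Q$, an irreducible quotient $V=Q/M$, and a symmetric equivariant bracket $Q\times Q\to\g$ whose values span $\g$, such that $[q, q]\bar q=0$ in $V$ for all $q\in Q$. So the cubic axiom of Harish-Chandra pairs is required only in $V$. By polarization,
\begin{equation}\label{cyclic}
[u, v]\bar w+[v, w]\bar u+[w, u]\bar v=0.
\end{equation}
In particular, $[M, M]V=0$, and $[u, q]\bar q=0$ for $u\in M$, $q\in Q$.

Let a Lie algebra $\g$ act on $V$. Let $a\in\g$ be non-nilpotent on $V$, and let $0\neq\eta\in V^*$ satisfy $a\eta=\lambda\eta$. We call $(a, \eta)$ a \emph{good pair} for $(\g, V)$ if one of the following conditions holds:
\begin{enumerate}
\item[(G1)] $\lambda=0$ and $\rho(a, \g\eta)$ is bounded;
\item[(G2)] $\dim\g\eta$ is bounded, and $a$ has at least $\sqrt p$ distinct eigenvalues on $V$.
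\end{enumerate}
In the next lemma superscripts denote the generalized eigenspaces of $a$.

\begin{lm}\label{transverse}
Let $(\g, Q, V)$ be a Harish-Chandra triple, $I$ an ideal of $\g$, and $U$ an irreducible quotient of the $I$-module $V$. Let $a\in I$ and $\eta\in U^*\subseteq V^*$ satisfy $a\eta=\lambda\eta$, and suppose that $\g\eta\neq I\eta$. Then the $I$-module $Q$ has a quotient $R$ with a nondegenerate invariant symmetric form, such that $U$ is a composition factor of $R$ and
\[\dim R^{\mu}\leq\dim(I\eta)^{\mu}+\dim(I\eta)^{-\mu} \ \text{ for all } \mu\neq\pm\lambda.\]
\end{lm}
\begin{proof}
Let $K\subseteq Q$ be the annihilator of $I\eta$. It is $a$-stable. For $w\in K$ the functional $\xi_w(x)=\eta(x\bar w)$ on $\g$ vanishes on $I$, and $\xi_{aw}=-\lambda\xi_w$. So $\xi_w=0$ for $w\in K^{\mu}$, $\mu\neq-\lambda$. By assumption there is $w\in K$ with $\xi_w\neq 0$. The form $\beta(u, v)=\xi_w([u, v])$ on $Q$ is nonzero, symmetric and $I$-invariant. Let $R$ be the quotient of $Q$ by its radical.

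We have $\beta(M, M)=0$. So $\beta$ either descends to $V$, or pairs $M$ with $V$ nontrivially. In both cases $R$ and $V$ have a common nonzero quotient, and $U$ is a composition factor of $R$ by Lemma \ref{clifford}. Finally, if $u\in K^{\mu}$, $v\in K^{-\mu}$ and $\mu\neq\pm\lambda$, then \eqref{cyclic} gives
\[\beta(u, v)=-\xi_u([v, w])-\xi_v([w, u])=0.\]
So the rank of $\beta$ on $Q^{\mu}\times Q^{-\mu}$ is at most the sum of the codimensions of $K^{\pm\mu}$ in $Q^{\pm\mu}$.
\end{proof}

\begin{cor}\label{good goes up}
Let $(\g, Q, V)$, $I$ and $U$ be as above. Then every good pair for $(I, U)$ is good for $(\g, V)$.
\end{cor}
\begin{proof}
For (G1) use \eqref{rho}, since $a$ kills $\g/I$. For (G2) we have $\g\eta=I\eta$, because otherwise $a$ would have at most $2+2\dim I\eta<\sqrt p$ eigenvalues on $U$.
\end{proof}

\section{Skew prolongations}

The \emph{skew prolongation} $\g^{[1]}$ of a Lie algebra $\g\subseteq\gl(V)$ is the $\g$-module of linear maps $B : V\to\g$ with $B(v)w=-B(w)v$. In this section $\g$ is a nonzero irreducible subalgebra of $\gl(V)$ which is spanned by the operators $B(v)$, $B\in\g^{[1]}$. Then $(\g, V\oplus\g^{[1]}, V)$ is a Harish-Chandra triple, whose only nonzero brackets are $[B, v]=[v, B]=B(v)$. We write $\tilde\g$ for the sum of $\g$ and the scalars.

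\begin{pr}\label{skew}
There is a good pair for $(\g, V)$.
\end{pr}
The rest of the section is the proof of this proposition.

\subsection{Imprimitive and decomposable modules}

\begin{lm}\label{imprimitive}
Suppose that $\g$ normalizes a commutative unital subalgebra $O\neq\Bbbk$ of $\End V$. Then $(\g, V)$ has a good pair. Moreover, $\g$ is not solvable, and this holds for every $p>2$.
\end{lm}
\begin{proof}
By Lemma \ref{clifford}, $O\simeq O_j$ and $V$ is free over $O$. Let $\h$ be the stabilizer of $\m$ in $\g$. Then $\g/\h$ is a nonzero $\h$-submodule of $(\m/\m^2)^*$. For $B\in\g^{[1]}$, let $\sigma_v\in\Der O$ be induced by $B(v)$. Since $B(fv)w=-B(w)(fv)$, we have
\begin{equation}\label{symbol}
B(fv)w=fB(v)w-\sigma_w(f)v \ \text{ for } f\in O.
\end{equation}

Assume that the rank of $V$ is greater than one. Replacing $w$ by $gw$ in \eqref{symbol}, we obtain $(\sigma_{fv}-f\sigma_v)(g)w\in Ov$. Taking for $v, w$ two members of a basis, we see that $\sigma$ is $O$-linear. Choose $B$, $v$ and $x\in\m$ with $\sigma_v(x)\equiv 1\pmod\m$, and set $a=B(xv)\in\h$. Then $a$ has rank one on $\m/\m^2$. By \eqref{symbol}, it maps $V/\m V$ onto the line spanned by $v$, with eigenvalue $-1$. Any nonzero $\eta$ killing $\m V+\Bbbk v$ satisfies (G1), by \eqref{rho}.

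Now let $V=O$. Then $E=B(1)$ is a derivation, and
\[B(f)g=\pi(f, g)+fE(g)-gE(f),\]
where $\pi(f, g)=\sigma_f(g)-fE(g)$ is a skew biderivation. Let $\eta$ be the evaluation $O\to O/\m$. Suppose that $\pi(x, y)\equiv 1\pmod\m$ for some $B$ and $x, y\in\m$. Then $a=B(xy)$ kills $\eta$ and acts on $\m/\m^2$ with rank two and eigenvalues $\pm1$. So (G1) holds.

Otherwise, all the elements
\[B(fv)(gw)-fB(v)(gw)-gB(fv)w+fgB(v)w=\pi(f, g)vw\]
lie in $\m$. They span a $\g$-submodule of $V$, hence $\pi=0$ for all $B$. Then $\g/\h$ is spanned by the classes of the derivations $E$. If $\dim\g/\h>1$, choose $B_1, B_2$ and $x_1, x_2\in\m$ with $E_i(x_k)\equiv\delta_{ik}$. Then $a=B_1(x_1)-B_2(x_2)$ satisfies (G1). If $\dim\g/\h=1$, choose $B$ and $x\in\m$ with $E(x)\equiv 1$. Then $\dim\g\eta\leq 2$, and $B(x)x^i=(i-1)E(x)x^i$. So $a=B(x)$ has $p$ distinct eigenvalues, and (G2) holds.

If $\pi(x, y)\equiv 1$, then $B(x^2)$ and $B(y^2)$ generate $\fsl_2$ on the span of $x, y$ in $\m/\m^2$. In the remaining cases the image of $\g$ in $\Der O$ contains $OE$ for a derivation $E$ such that $E(x)=1$ for some $x$. This subalgebra is perfect, because $[E, xfE]-[xE, fE]=2fE$. So $\g$ is not solvable.
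\end{proof}

\begin{lm}\label{tensor}
If $V=V_1\otimes V_2$ with $\dim V_i>1$, and $\g\subseteq\gl(V_1)\otimes 1+1\otimes\gl(V_2)$, then $(\g, V)$ has a good pair.
\end{lm}
\begin{proof}
Take $B\neq 0$ and nonzero $u\in V_1$, $x\in V_2$. The image of $B(u\otimes x)$ lies in $\g(u\otimes x)\subseteq V_1\otimes x+u\otimes V_2$. Projecting to $V_1/\Bbbk u\otimes V_2/\Bbbk x$, we find functionals $\alpha_{u, x}$, $\beta_{u, x}$ such that
\[B(u\otimes x)(u'\otimes x')=\alpha_{u, x}(u')u\otimes x'+\beta_{u, x}(x')u'\otimes x.\]
Skew-symmetry gives $\alpha_{u, x}(u')=-\beta_{u', x'}(x)$ for $u'\notin\Bbbk u$, $x'\notin\Bbbk x$. So $\alpha_{u, x}$ does not depend on $u$, and $B\neq 0$ implies that $\alpha_{u, x}(u)\neq 0$ for some $u, x$. Then $a=B(u\otimes x)$ is not nilpotent. Let $\eta=\eta_1\otimes\eta_2\neq 0$, where $\eta_1(u)=\eta_2(x)=0$. We have $a\eta=0$ and $\g\eta\subseteq V_1^*\otimes\eta_2+\eta_1\otimes V_2^*$, so $\rho(a, \g\eta)\leq 2$.
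\end{proof}

From now on we assume that neither of these lemmas applies. Then every non-scalar ideal of $\tilde\g$ acts irreducibly. Indeed, it generates an algebra $\mathrm{Mat}_l\otimes O_j$, where $j=0$ by Lemma \ref{imprimitive}, and $l=\dim V$ by Lemma \ref{tensor}.

\subsection{Reduction to a simple algebra}

\begin{lm}\label{heisenberg}
Let $\n\subseteq\tilde\g$ be a nilpotent subalgebra with $(\ad a)^5\tilde\g=0$ for all $a\in\n$. Then $[\n, \n]$ acts nilpotently on $V$.
\end{lm}
\begin{proof}
Regard $B\in\g^{[1]}$ as a map $V\otimes V\to V$. For $a\in\n$, let $a_0, a_1, a_2$ denote composition with $a$ in the value and in the two arguments. These operators commute. We have $(a_0-a_2)^5B=0$ by assumption, and $(a_0-a_1)^5B=0$ by skew-symmetry. Hence $(a_1-a_2)^{10}B=0$. So there is a nonzero $y\in V^*\otimes V^*$ that is killed by $\delta(a)^{10}$ for all $a\in\n$, where $\delta(a)=a\otimes 1-1\otimes a$.

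Each $a^p$ commutes with $\g$, so $a$ has a single eigenvalue $\chi(a)$ on $V^*$. Suppose that the lemma fails, and let $\n^i$, $i\geq 2$, be the last term of the lower central series on which $\chi\neq 0$. Then $\n^{i+1}$ kills every composition factor of the $\n$-module $V^*$, and $\n^i$ acts on it by the scalars $\chi$. Choose $a\in\n$ and $b\in\n^{i-1}$ with $\chi([a, b])=1$.

The vector $y$ has a nonzero class in some composition factor of the $\n\oplus\n$-module $V^*\otimes V^*$. On this factor $[\delta(a), \delta(b)]=2$ and $\delta(a)^p=\delta(b)^p=0$. So the factor is a sum of copies of $\Bbbk[x]/(x^p)$, on which $\delta(a)$ and $\delta(b)$ act as $2\partial$ and $x$. But the kernels of $\partial^{10}$ and $x^{10}$ intersect trivially for $p>20$.
\end{proof}

Let $\tilde S/\Bbbk$ be a minimal ideal of $\tilde\g/\Bbbk$. If it is abelian, then Lemma \ref{heisenberg} shows that $\tilde S$ is abelian, contrary to its irreducibility. So it has the form $S\otimes O_j$. If $j>0$, apply Lemma \ref{heisenberg} to the preimage $\n$ of $S\otimes\m^{j(p-1)/2}$. Then $[\n, \n]$ is a nonzero ideal of $\tilde S$ acting nilpotently, which is again impossible. Therefore, $S=\tilde S/\Bbbk$ is simple. An element of $\tilde\g$ centralizing $S$ centralizes $\tilde S$, since $S$ is perfect. Thus
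\[S\subseteq\tilde\g/\Bbbk\subseteq\Der S.\]

\begin{lm}
If $S$ is classical, then $(\g, V)$ has a good pair.
\end{lm}
\begin{proof}
We have $B(v)V\subseteq\g v$ and $V=\g V$. As $\g$ has a basis consisting of operators $B(v)$, it follows that $\dim V\leq(\dim\g)^2\leq(\dim S+2)^2$. Lift $V$ to an $\s$-module. The image of $\s$ is the ideal $[\tilde S, \tilde S]$ of $\g$. If the rank of $S$ is large, use Lemma \ref{few weights} and Corollary \ref{good goes up}.

Otherwise $\dim\g$ is bounded, and it suffices to find a singular non-nilpotent $a\in\g$. If the rank is at least two, take an element of a Cartan subalgebra of $\s$ in the kernel of a weight of $V$. Let $S=\fsl_2$ and $B\neq 0$. If all $B(v)$ are nilpotent, then $B(V)$ embeds into $\fsl_2$ as a space of nilpotent elements. So $B(v)=\phi(v)e$ for a functional $\phi$, and $B(v)v=0$ gives $B=0$. Hence some $a=B(v)$ is not nilpotent, and it is singular.
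\end{proof}

\subsection{Algebras of Cartan type}

Let $S$ be of Cartan type in $m$ variables, and let $\tilde S_{(i)}$ be the preimage of $S_{(i)}$. Choose an irreducible quotient $U=V/V_1$ of the $\tilde S_{(0)}$-module $V$.

\begin{lm}\label{top is small}
We have $\dim U\leq 2(m+1)^3$.
\end{lm}
\begin{proof}
First we show that $V_1\neq 0$. Let $d\geq p-2$ be the top degree of $\gr S$, and $j=\lfloor d/2\rfloor-1$. Suppose that $S_{(j)}$ is abelian. Then $[ux, u'y]=0$ for $x, y\in\gr_dS$ and all monomials $u, u'$ in $\ad\gr_{-1}S$ of length at most $d-j$. The Leibniz rule gives $[x, uu'y]=0$. Since $2(d-j)>d$, we obtain $[x, \gr_{-1}S]=0$, contrary to transitivity. So $[\tilde S_{(j)}, \tilde S_{(j)}]$ is a nonzero ideal of $\tilde S_{(0)}$. It acts nilpotently by Lemma \ref{heisenberg}, which applies because $3j-2>d$. Hence $V_1\neq 0$.

Let $\mathcal B$ be an irreducible $\tilde S$-submodule of $\g^{[1]}$. The pairing $\mathcal B\otimes V\to\tilde\g/\tilde S$ is $\tilde S$-invariant, so its image has dimension at most one. Thus $\g'=\tilde S+\mathcal B(V)$ is a Lie algebra with $\dim\g'/\tilde S\leq 1$ and $\g'^{[1]}\neq 0$. Below $B$ runs over $\g'^{[1]}$. Let $\h$ be the stabilizer of $V_1$ in $\g'$, and set $T=\g'/\h$, $t=\dim T$. By maximality of $S_{(0)}$ we have $\h\cap\tilde S=\tilde S_{(0)}$, so $t\leq m+1$.

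Each $w\in V_1$ defines a map $J_w : T\to U$, $x\mapsto xw+V_1$, and these maps have no common kernel. Each $B$ defines a map $X_B : V\to T$. Not all $X_B$ vanish, since the $B(v)$ span a non-scalar ideal of $\g'$, and such an ideal contains $[\tilde S, \tilde S]$. Skew-symmetry reads
\begin{equation}\label{jets}
B(w)v+V_1=-J_w(X_B(v)) \ \text{ for } w\in V_1, \ v\in V.
\end{equation}

Suppose that $\xi=X_B(w)\neq 0$ for some $B$ and $w\in V_1$. For $v\in V_1$, \eqref{jets} gives $J_v(\xi)\in J_w(T)$. So the vectors $J_v(\xi)$ span a space of dimension at most $t$. The sum of these spaces over all such $\xi$ is a nonzero $\h$-submodule of $U$. Therefore, $\dim U\leq t^2$.

Otherwise, every $X_B$ factors through $U$, and $B(w)\in\h$ acts on $U$ as $-J_wX_B$ for $w\in V_1$. These operators have rank at most $t$, and they span a nonzero ideal $\mathcal J$ of the image $\bar\h\subseteq\gl(U)$. Since $U=\mathcal JU$, it is enough to show that $\dim\bar\h\leq 2t^2$.

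Let $\n$ be the kernel of the action of $\h$ on $T$. Then $\dim\h/\n\leq t^2$, and $\n$ is solvable, as $\n\cap\tilde S\subseteq\tilde S_{(1)}$. Let $\A\simeq\mathrm{Mat}_l\otimes O$ be the algebra generated by $\n$ in $\End U$. For $y\in\n$ we have $yJ_w=J_{yw}$ and $X_By=-X_{yB}$. So $\mathcal J$ is an $\A$-bimodule, and $[\mathcal J, \A]\subseteq\A$. Write $\mathcal J=\mathrm{Mat}_l\otimes\mathcal J'$, where $\mathcal J'$ centralizes $\mathrm{Mat}_l$. If $l>1$, then $\mathcal J'\subseteq O$, whence $\mathcal J=\A$. Then the image of $\n$ in $\mathrm{Mat}_l$ is a solvable Lie ideal that generates $\mathrm{Mat}_l$, which is absurd. Thus $\A=O$, and $\dim\bar\h\leq t^2+\dim O$.

The image of $\mathcal J$ in $\Der O$ is an $\h$-stable $O$-submodule of dimension at most $t^2$. If it is nonzero, it contains a derivation that does not preserve $\m$, hence a free submodule, and $\dim O\leq t^2$. If it is zero, then the operators $J_wX_B$ are $O$-linear. The image of one of them is not contained in $\m U$, so $\dim O\leq t$.
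\end{proof}

\begin{lm}
If $S$ is of Cartan type, then $(\g, V)$ has a good pair.
\end{lm}
\begin{proof}
Let $m$ be bounded. Choose $a\in\g\cap\tilde S_{(0)}$ as in (C3), and an eigenvector $\eta\in U^*$. Then $\dim\tilde S\eta\leq m+\dim U$. So (G2) holds for the ideal $\g\cap\tilde S$, and Corollary \ref{good goes up} applies.

Let $m$ be large, and let $\pp\subseteq\g$ be the last term of the derived series of $\tilde S_{(0)}$. It is perfect, and it maps onto $\s$ with a nilpotent kernel $\n$. So every nonzero quotient of $\pp$ maps onto $\s/Z(\s)$. Let $U'$ be an irreducible quotient of the $\pp$-module $U$. We claim that $\n$ acts on $U'$ by scalars.

If not, choose a minimal $\pp$-submodule $\mathsf a/\Bbbk$ in the image of $\n$ in $\gl(U')/\Bbbk$. Then $[\mathsf a, \mathsf a]\subseteq\Bbbk$, and $\mathsf a$ is abelian or a Heisenberg algebra. By irreducibility, $\pp$ acts on $\mathsf a$ nontrivially. If $\mathsf a$ is abelian, it generates some $O_j$, and $\s/Z(\s)$ is a subquotient of $\Der O_j$. Comparing toral ranks, we get $j\geq m/2-2$. If $\mathsf a$ is a Heisenberg algebra of dimension $2j+1$, then $(2j+1)^2\geq\dim\s/Z(\s)$. In both cases $p^j\leq\dim U'\leq 2(m+1)^3$, which is impossible. This proves the claim.

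Since $\pp$ is perfect and projective representations of $\s$ lift, $\pp$ acts on $U'$ through $\s$. Take $\eta\in U'^*$ and a lift $a\in\pp$ of the coroot from Lemma \ref{few weights}. The element $a$ kills $\tilde\g/\tilde S$ and $\tilde S_{(0)}/\pp$, and $0<\rho(a, S/S_{(0)})\leq 4$. So (G1) follows from \eqref{rho}. This completes the proof of Proposition \ref{skew}.
\end{proof}

\section{Marked subalgebras}

In Sections 4, 6 and 7, $L$ is a simple Lie superalgebra with $L_{\bar 1}\neq 0$. A \emph{marked subalgebra} is a couple $(P, a)$, where $P$ is a proper subalgebra of $L$, the element $a\in P_{\bar 0}$ is not nilpotent on $L$, and $\rho(a, L/P)$ is bounded.

\begin{theorem}\label{marked}
The superalgebra $L$ has a marked subalgebra.
\end{theorem}

Set $\g=L_{\bar 0}$, and choose an irreducible quotient $V=L_{\bar 1}/M$. Since $[L_{\bar 1}, L_{\bar 1}]+L_{\bar 1}$ is an ideal, $(\g, L_{\bar 1}, V)$ is a Harish-Chandra triple.

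\begin{lm}\label{coadjoint}
Let $a\in\g$ be non-nilpotent on $V$, and let $\eta\in V^*$ be an eigenvector of $a$. If (G1) holds or $\dim\g\eta$ is bounded, then $L$ has a marked subalgebra.
\end{lm}
\begin{proof}
Let $P$ be the stabilizer of the line $\Bbbk\eta\subseteq L^*$. It contains $a$, and it is proper because $\ker\eta$ is not an ideal. The pairing $\eta([x, v])$ identifies $(L/P)_{\bar 1}$ with $(\g\eta)^*$. Besides, $(L/P)_{\bar 0}\otimes\Bbbk\eta$ is a quotient of $\g\eta$.
\end{proof}

\begin{lm}\label{dichotomy}
For every $p>2$ one of the following statements holds.
\begin{enumerate}
\item There are an ideal $I$ of $\g$ and an irreducible quotient $U$ of the $I$-module $V$, such that the image of $I$ in $\gl(U)$ is nonzero and is spanned by the values of its skew prolongation.
\item $V=L_{\bar 1}$ is a faithful $\g$-module, every $\ad$-nilpotent element of $\g$ is nilpotent on $V$, and $\g$ has no nonzero abelian ideals.
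\end{enumerate}
\end{lm}
\begin{proof}
Set $I=[M, L_{\bar 1}]$. By \eqref{cyclic}, each $u\in M$ defines an element $\bar q\mapsto[u, q]$ of the skew prolongation of the image of $I$ in $\gl(V)$. By skew-symmetry it descends to every quotient of the $I$-module $V$. If $IV\neq 0$, then $IV=V$, and (1) holds.

If $IV=0$, then the sum of $M$ and the annihilator of $V$ in $\g$ is a proper ideal of $L$, hence zero. Let $x$ be nilpotent on $\g$. For $i\gg 0$ the derivation $(\ad x)^{p^i}$ of $L$ kills $\g$, so it is a scalar $c$ on $V$. Then $2c[V, V]=0$, and $c=0$. In particular, an abelian ideal acts nilpotently on $V$, and so it is zero.
\end{proof}

In the first case Theorem \ref{marked} follows from Proposition \ref{skew}, Corollary \ref{good goes up} and Lemma \ref{coadjoint}. So we assume (2). Let $I=S\otimes O$ be a minimal ideal of $\g$, and $U_1$ an irreducible quotient of the $I$-module $V$. It is nontrivial. Since $S\otimes\m$ acts nilpotently, $U_1$ is an $S$-module. We identify $S$ with $S\otimes 1$.

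\begin{lm}
If $S\not\simeq\fsl_2$, then $(I, U_1)$ has a good pair.
\end{lm}
\begin{proof}
If $S$ is classical of bounded rank, take a weight vector $\eta$ and a nonzero element of the Cartan subalgebra that kills it. If $S$ is of Cartan type, then $S_{(1)}$ acts nilpotently on $U_1^*$. So the element $a$ of (C3) has an eigenvector $\eta$ killed by $S_{(1)}$, and (G2) holds when $m$ is bounded.

In the remaining cases $\s$ is $\fsl_r$, $\mathfrak{so}_r$ or $\mathfrak{sp}_r$ with $r$ large. Let $\pp=S$ if $S$ is classical, and let $\pp$ be the preimage of $\s$ in $S_{(0)}$ otherwise. Let $U$ be an irreducible quotient of the $\pp$-module $U_1$, and $\pi : V\to U$ the projection. Then $U$ is an $\s$-module on which all nilpotent elements act nilpotently. Hence it is restricted. By Lemma \ref{few weights} and \eqref{rho}, it suffices to show that $U$ has at most $r^5$ weights. We may assume that $U$ is nontrivial.

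Choose $t\in\pp$ that lifts a diagonal element of $\s$ separating the weights of restricted modules. By weight vectors we now mean generalized eigenvectors of $t$. The subspace $K=\{x\in\g\mid\pi(xV)=0\}$ is $t$-stable. It contains $S\otimes\m$, and also $S_{(1)}$ in the Cartan case. Since $t$ kills $\g/I$, we have $\rho(t, \g/K)\leq 2r^2$. Let $\Omega$ be the set of weights of $\g/K$. Choose weight vectors $u_i, v_i\in V$, $i\leq 2r^2$, such that the $[u_i, v_i]$ span the nonzero weight spaces of $\g/K$. Let $\Sigma$ be the set of weights of the $u_i$ and $v_i$.

The module $U$ is the sum of the images of the root vectors. So each weight $\nu$ of $U$ is the weight of some $\pi([u_i, v_i]w)\neq 0$, where $w$ is a weight vector. By \eqref{cyclic}, one of $\pi([u_i, w]v_i)$ and $\pi([v_i, w]u_i)$ is nonzero. Hence $\nu\in\Omega+\Sigma$. This set has at most $(2r^2+1)4r^2\leq r^5$ elements.
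\end{proof}

By Corollary \ref{good goes up} and Lemma \ref{coadjoint}, the next lemma completes the proof of Theorem \ref{marked}.

\begin{lm}
If $S\simeq\fsl_2$ for every minimal ideal of $\g$, then $L$ has a marked subalgebra.
\end{lm}
\begin{proof}
The module $U_1$ is restricted, of dimension $2\leq d\leq p$. Let $h\in S$ be the coroot. If $d$ is odd, then $h$ and a vector of weight zero form a good pair.

Let $d\geq 4$ be even, and let $\eta\in U_1^*$ be a highest vector. The weights of $I\eta$ are $d-1$ and $d-3$. If $\g\eta\neq I\eta$, then Lemma \ref{transverse} gives $\dim R^{d-3}\leq 1$. All composition factors of $R$ are isomorphic to $U_1$, so $R\simeq U_1$. But the invariant form on $U_1$ is skew. Hence $\dim\g\eta=2$, and Lemma \ref{coadjoint} applies.

So we may assume that $d=2$ for all minimal ideals. If there are two of them, then an irreducible quotient of $V$ over their sum is $\Bbbk^2\otimes\Bbbk^2$. The difference of the two coroots and a highest vector form a good pair.

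It remains to consider the case of a unique minimal ideal. Then $\g\subseteq\Der I$, so $\g=(\fsl_2\otimes O)\rtimes\dd$ with $\dd\subseteq\Der O$. If $\dd=0$, then $\dim\g=3$, and Lemma \ref{coadjoint} applies. Let $\dd\neq 0$. The stabilizer $\dd_0$ of $\m$ in $\dd$ is proper, by minimality of $I$. Set $\h=I+\dd_0$.

Since $\Bbbk^2$ has no self-extensions, $V=\Bbbk^2\otimes N$. The relations of $\fsl_2\otimes O$ make $N$ an $O$-module, and it is free by Lemma \ref{clifford}. Let $\omega$ be the symplectic form on $\Bbbk^2$. Identify $S^2\Bbbk^2$ with $\fsl_2$ by $(\alpha\beta)\gamma=\omega(\alpha, \gamma)\beta+\omega(\beta, \gamma)\alpha$. Then
\[[\alpha\otimes u, \beta\otimes v]=\alpha\beta\otimes b(u, v)+\omega(\alpha, \beta)X(u, v),\]
where $b$ is symmetric with values in $O$, and $X$ is skew with values spanning $\dd$. The invariance of the bracket modulo $I$ gives $X(fu, v)=X(u, fv)$ for $f\in O$. In particular, the rank of $N$ is at least two. The identity \eqref{cyclic} for $\alpha\otimes u$, $\beta\otimes v$, $\beta\otimes w$ reads
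\begin{equation}\label{ternary}
X(u, v)w+X(u, w)v=2b(v, w)u-b(u, v)w-b(u, w)v.
\end{equation}

Suppose that $N$ has a basis $v', w'$. Put $u\in\m N$, $v=xv'$, $w=yw'$ in \eqref{ternary}, where $x, y\in\m$. We get $X(u, v)(y)w'+X(u, w)(x)v'\in\m N$. Hence $X(\m N, \m N)\subseteq\dd_0$. So $P=\h\oplus(\Bbbk^2\otimes\m N)$ is a proper subalgebra, and $\rho(h, L/P)=4$.

Suppose that the rank of $N$ is at least three. Let $u, w$ be independent modulo $\m N$, and let $\phi : N\to O$ be an $O$-linear surjection killing $u$ and $w$. For $x\in\m$ set $a_0=X(u, xw)$. By \eqref{ternary},
\begin{equation}\label{image}
(a_0+b(u, xw))N\subseteq Ou+Ow+xN.
\end{equation}
Commuting this operator with $f\in O$ and applying $\phi$, we obtain $a_0(f)\in xO$. By bilinearity, $X(N, \m N)\subseteq\dd_0$. Therefore,
\[[\delta, a_0]\equiv X(u, \delta(x)w)\equiv\delta(x)(0)X(u, w)\pmod{\dd_0} \ \text{ for } \delta\in\dd.\]
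Choose $u, w, x$ so that $X(u, w)(x)\equiv 1\pmod\m$. Then $a_0$ acts on $\g/\h$ with rank one and eigenvalue $-1$. Set $c=b(u, xw)(0)$ and $a=a_0+ch$. Let $\eta=\alpha^*\otimes\phi_0$, where $\alpha^*\circ h=\alpha^*\neq 0$ and $\phi_0$ is $\phi$ modulo $\m$. By \eqref{image}, $a\eta=0$, and $a$ has rank at most two on $\alpha^*\otimes(N/\m N)^*$. Since $\h\eta\subseteq\alpha^*\otimes(N/\m N)^*+(\Bbbk^2)^*\otimes\phi_0$, we get $\rho(a, \g\eta)\leq 4$. So (G1) holds.
\end{proof}

\section{Linear superalgebras}

Let $\f$ be a Lie superalgebra generated by an even element $t$ and the eigenspaces $\f^{\alpha}$, $\alpha\neq 0$, of $\ad t$. Let $M$ be an irreducible $\f$-module on which $t$ is diagonalizable. If $tM=0$, then $M$ is trivial. Otherwise,
\begin{equation}\label{two steps}
M=tM+\sum_{\alpha\neq 0}\f^{\alpha}tM.
\end{equation}
Indeed, the right-hand side is a submodule, since each $\f^{\alpha}$ maps $\ker t$ to $tM$.

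\begin{pr}\label{linear}
Let $\f\subseteq\gl(F)$ be as above and irreducible, where $t\neq 0$ is diagonalizable of bounded rank. If $\dim F$ is large, then $[\cc, \cc]\subseteq\f\subseteq\cc$ for a standard subalgebra $\cc$.
\end{pr}
\begin{proof}
The associative superalgebra $\A$ generated by $\f$ is $\End F$ or $\q(F)$. If $F^*$ is not isomorphic to $F$ up to parity, set $\cc=\A$. Otherwise, $\f$ preserves a nondegenerate homogeneous form, which induces a superinvolution $*$ of $\A$. The superalgebra $\q(F)$ has no superinvolution, because it would act on the odd part of the ordinary center by a scalar whose square is both $1$ and $-1$. So $\A=\End F$, the form is symmetric or skew, and we let $\cc$ be $\osp(F)$ or $\pe(F)$. In all cases there is an equivariant projection $\mathrm{pr} : F\otimes F^*=\gl(F)\to\cc$. It is the identity, the averaging over conjugation by $\theta$, or $y\mapsto(y-y^*)/2$.

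Let $W=tF$, and let $\mathcal E$ be the image of $\mathrm U(\f)$ in $\End F\times\End F^*$. Let $e\in\mathcal E$ be the polynomial in $t$ that acts as the projection onto $W$ and onto $W^*$. Each of our generators $x$ satisfies $(1-e)x(1-e)=0$. So it has bounded rank, and $e\mathcal Ee$ is generated by the elements $exe$ and $exx'e$. Since $\dim e\mathcal Ee$ is bounded, there is a set $X$ of homogeneous generators, of bounded size, such that $e\mathcal Ee$ lies in the span of nonempty words in $X$. The subspace
\[N=\{y\in\f\mid xyx'=0 \text{ for all } x, x'\in X\}\]
has bounded codimension in $\f$. A nonempty word $u$ in $X$ acts on $y\in N\subseteq F\otimes F^*$ as $u\otimes 1+1\otimes u$, because the other terms of its coproduct kill $y$.

It follows that $\mathrm{pr}(by)\in\f$ for all $b\in\End W\subseteq\End F$ and $y\in N$. Indeed, in the self-dual case we apply an element of $e\mathcal Ee$ that acts on $F$ as $b$, and we obtain $2\mathrm{pr}(by)$. In the other case the density theorem gives $(\mathrm{pr}(b), 0)\in e\mathcal Ee$, and we obtain $\mathrm{pr}(b)y=\mathrm{pr}(by)$.

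Consider the $\f$-equivariant bilinear map $\beta : F\times F^*\to\cc/\f$ induced by $\mathrm{pr}$. We have shown that $\beta(W, NW^*)=0$. By \eqref{two steps}, $F^*=\f W^*$, so $NW^*$ has bounded codimension. Thus $\beta(w, -)$ has bounded rank for $w\in W$. Since $F=\f W$, equivariance shows that $\beta(v, -)$ has bounded rank for every $v\in F$. Symmetrically, so does $\beta(-, \phi)$ for every $\phi\in F^*$.

Choose $v$ for which the rank of $\beta(v, -)$ is maximal, and let $K$ be the kernel of this map. Since the rank does not grow on the lines through $v$, we have $\beta(F, K)\subseteq\beta(v, F^*)$. As $K$ has bounded codimension, $\dim\cc/\f$ is bounded.

The kernel $\f_1$ of the action of $\f$ on $\cc/\f$ has bounded codimension in $\cc$. For a homogeneous $v\neq 0$ in $F$ or $F^*$, the space $\cc v$ has codimension at most one, so $\f_1v$ has bounded codimension. Applying this to a submodule and to its annihilator, we see that $F$ is irreducible over $\f_1$. The supercentralizer of $\f_1$ is $\D$. Otherwise, $\cc$ is not of type $\q$ while $\f_1$ generates some $\q(F)$, which contradicts either the codimension of $\f_1$ or the first paragraph. So every $\f_1$-invariant pairing of $F$ with $F^*$ is $\cc$-invariant. This applies to all coordinates of $\beta$. Therefore, $\mathrm{pr}([\cc, \gl(F)])\subseteq\f$.
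\end{proof}

\section{A descent}

\begin{pr}\label{descent}
Either $L$ has a proper subalgebra of bounded codimension, or $L$ has a Weisfeiler filtration with the following properties: $\dim F$ is large, $\G_{-3}=0$, and for a standard $\cc\subseteq\gl(F)$ the superalgebra $\fs=[\cc, \cc]$ is an ideal of $\G_0$ that kills $\G_{-2}$.
\end{pr}

Let $(P, a)$ be a marked subalgebra with $\rho(a, L/P)\leq c$. We may assume that $P$ is maximal. Let $\G=\gr L$, and let $t\in\Der\G$ be the semisimple part of the derivation induced by $a$. It is nonzero on $F$. Let $\f$ be the subalgebra of $\G_0+\Bbbk t$ generated by $t$ and by its eigenspaces with nonzero eigenvalues. It is an ideal. By Lemma \ref{clifford}, $t$ is nonzero on each composition factor of the $\f$-module $F$. So there are at most $c$ such factors, and $F=\f F$. The last equality implies that
\begin{equation}\label{depth}
\text{if $i>0$ and $t$ kills $\G_{-i}$ and $\G_{-i-1}$, then $\G_{-i-1}=[\f F, \G_{-i}]=0$.}
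\end{equation}
Thus the depth of $\G$ is at most $2c+1$. If $\dim F$ is bounded, then so is $\dim L/P$.

Assume that $\dim F$ is large, and let $F_1$ be an irreducible $\f$-submodule of $F$. By Proposition \ref{linear}, the image of $[\f, \f]\subseteq\G_0$ in $\gl(F_1)$ contains a copy of $\fsl_n$, $n\geq\dim F_1/5$, over which $F_1$ is a sum of natural, dual and trivial modules. Let $\mathsf b\subseteq P_{\bar 0}$ consist of the elements whose classes lie in $[\f, \f]$ and map to $\fsl_n$. The kernel of $\mathsf b\to\fsl_n$ acts nilpotently on $F$. Hence all composition factors of the $\mathsf b$-module $L$ are restricted $\fsl_n$-modules.

Likewise, $\f$ acts on the composition factors of $\G_-$ through its image in $\gl(F_1)$. In this image the spaces $\f^{\alpha}$ have total dimension at most $10cn$. By \eqref{two steps}, the nontrivial composition factors of $\G_-$ have total dimension at most $11c^2n$. An irreducible restricted $\fsl_n$-module other than the natural, dual and trivial ones has a Weyl orbit of at least $\binom n2$ weights. So only these three modules occur in $L/P$.

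Choose $\tau\in\mathsf b$ lifting a diagonal matrix that separates the weights of restricted modules. Its generalized eigenspaces give a grading $L=\oplus L^{\mu}$ by weights of $\fsl_n$. Lift the matrix units $E_{ij}$, $i\neq j$, to elements $e_{ij}\in\mathsf b^{\ep_i-\ep_j}$. The only eigenvalue of $[e_{ij}, e_{ji}]$ on $L^{\mu}$ is $\mu(E_{ii}-E_{jj})$. So, without changing the grading, we may assume that $\tau$ is a combination of these brackets and that $\mathsf b$ is generated by the $e_{ij}$. For $h=[e_{12}, e_{21}]$ we have $\rho(h, L/P)\leq 22c^2$.

Among the proper subalgebras containing all $P^{\mu}$, $\mu\neq 0$, choose one for which $\rho(h, L/-)$ is minimal. We may take it to be a maximal subalgebra, and we denote it again by $P$. It contains $\mathsf b$. Call a weight \emph{long} if it is different from $0$ and all $\pm\ep_i$. Then $L^{\mu}=P^{\mu}$ for every long $\mu$.

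\begin{lm}\label{no steps}
Let $W\supseteq P$ be a super-subspace of $L$ which is stable under all $P^{\mu}$, $\mu\neq 0$. Then $W/P$ or $L/W$ has no nonzero weights.
\end{lm}
\begin{proof}
Let $N$ be the set of $x\in L^0$ such that $[x, W^{\nu}]\subseteq W^{\nu}$ for all $\nu\neq 0$. We claim that $P'=N\oplus(\oplus_{\mu\neq 0}W^{\mu})$ is a subalgebra. If $\mu$, $\nu$ and $\mu+\nu$ are nonzero, then one of them is long, and so $[W^{\mu}, W^{\nu}]\subseteq W$. It remains to show that $x=[y, z]\in N$ for $y\in W^{\mu}$, $z\in W^{-\mu}$, $\mu\neq 0$. Let $w\in W^{\nu}$, $\nu\neq 0$. If $\mu$ or $\nu$ is long, then clearly $[x, w]\in W$. So let $\mu=\ep_l$.

If $\nu=\pm\ep_j$ with $j\neq l$, then $[y, w]$ and $[z, w]$ have long weights. So they preserve $W$, and $[x, w]\in W$ by the Jacobi identity. If $\nu=\ep_l$, take $j\neq l$. By the previous case,
\[[e_{jl}, [x, w]]=[[e_{jl}, x], w]+[x, [e_{jl}, w]]\in W.\]
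So the class of $[x, w]$ in $L/W$ is killed by $e_{jl}$. It is also killed by $e_{lj}$, since $2\ep_l-\ep_j$ is long. As $[e_{lj}, e_{jl}]$ is invertible on $(L/W)^{\ep_l}$, this class is zero. The case $\nu=-\ep_l$ is symmetric, and the claim follows.

If both $\mathsf b$-modules $W/P$ and $L/W$ have nonzero weights, then $P'$ is proper and $\rho(h, L/P')=\rho(h, L/W)<\rho(h, L/P)$. This contradicts the choice of $P$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{descent}]
Define $\G$, $F$, $t$ and $\f$ anew, starting with the marked subalgebra $(P, h)$. The element $h$ is nilpotent on $\G_0/(\G_0\cap\f)$. So all composition factors of this $\mathsf b$-module are trivial, and $\G_0^{\mu}\subseteq\f$ for $\mu\neq 0$. Therefore, Lemma \ref{no steps} applies to the preimage in $L_{(-1)}$ of any $\f$-submodule of $F$. Since $t$ is nonzero on every composition factor of $F$, it follows that $F$ is irreducible over $\f$, and that $t$ kills $\G_{-i}$ for $i\geq 2$. By \eqref{depth}, $\G_{-3}=0$. Finally, $\dim F\geq n$, and the rank of $t$ on $F$ is at most $22c^2$. So Proposition \ref{linear} gives $[\f, \f]=\fs$.
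\end{proof}

\section{The superalgebras of large rank}

\begin{theorem}\label{large rank}
If $L$ has a filtration as in Proposition \ref{descent}, then $L$ belongs to one of the classical series, or $L$ is of Cartan type $W$, $S$, $H$, $K$, $HO$, $SHO$, $KO$ or $SKO$.
\end{theorem}

We prove this in several lemmas. The superalgebra $\G_0$ normalizes $\D$ and the space of $\fs$-invariant forms on $F$. Hence $\fs\subseteq\G_0\subseteq\cc+\D$. If $\G_{-2}\neq 0$, then $\cc$ preserves a skew form, and $\G_-$ is its Heisenberg superalgebra.

Fix the diagonal Cartan subalgebra $\mathsf t$ of $\fs_{\bar 0}$ and the usual weight basis of $F$. The weights of $F$ are $\ep_i$ for $\gl$ and $\q$, and $\pm\ep_i$ for $\osp$ and $\pe$. For $\osp$ the weight zero may also occur. Since $p$ and the rank are large, distinct integral combinations of the $\ep_i$ of bounded length are distinct on $\mathsf t$. Let $e_1, \ldots, e_n$, with $n$ large, be basis vectors of weights $\ep_1, \ldots, \ep_n$ that span a natural module of a subalgebra $\fsl_n\subseteq\fs_{\bar 0}$. Let $f_i\in F^*$ be the dual basis vectors.

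To avoid signs, we tensor all spaces with a Grassmann algebra $\Lambda$ on infinitely many generators, and we write formulas for even elements. Terms containing $\langle\ ,\ \rangle$ are absent for $\gl$ and $\q$.

\subsection{Traceless tensors}

Let $T$ be $F\otimes F\otimes F^*$ or $F^*\otimes F^*\otimes F$. A \emph{contraction} applies a $\cc$-invariant pairing to two of the factors. These pairings are $\phi(dv)$ with $d\in\D$, the form, and the dual form. Let $T^0$ be the common kernel of all contractions. The tensors $e_i\otimes e_j\otimes f_l$, respectively $f_i\otimes f_j\otimes e_l$, with distinct $i, j, l\leq n$, are called \emph{elementary}.

\begin{lm}\label{traceless}
The $\fs$-submodule $G$ generated by the elementary tensors contains $T^0$.
\end{lm}
\begin{proof}
The two cases are symmetric, so let $T=F\otimes F\otimes F^*$. Say that a vector \emph{avoids} $i$ if it has no components of weights $\pm\ep_i$. Let $w_1, w_2, w_3$ avoid $i, j, l$, and let all their mutual contractions vanish. A multiple of $\mathrm{pr}(w_1\otimes f_i)\in\fs\otimes\Lambda$ sends $e_i$ to $w_1$, and kills $e_j$, $f_l$, $w_2$ and $w_3$. Similar operators send $e_j$ to $w_2$ and $f_l$ to $w_3$. Hence $w_1\otimes w_2\otimes w_3\in G\otimes\Lambda$.

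Now let $v_1, v_2, v_3$ be multiples of basis vectors. For each couple $a<b$ of factors that can be contracted, take a new index $i$. Add $e_i$ to $v_a$, and add to $v_b$ the vector $y_{ab}$ of weight $-\ep_i$ that makes the contractions of these two factors vanish. It depends linearly on the contractions of $v_a$ with $v_b$. The product of the three corrected vectors lies in $G\otimes\Lambda$. Its component of weight zero in the new indices gives
\[v_1\otimes v_2\otimes v_3\equiv-\sum_{a<b}e_i\otimes y_{ab}\otimes v_c\pmod{G\otimes\Lambda},\]
where $v_c$ is the third vector, and the factors stand in their places. The same congruence, applied to a term on the right, shows that the class of this term does not depend on $i$. So the projection $T\to T/G$ factors through the contractions.
\end{proof}

With two factors in place of three, the second paragraph shows that a bilinear form vanishing on all orthogonal couples of bounded support is a multiple of $\langle\ ,\ \rangle$.

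\subsection{The degenerate cases}

Unless $\cc=\osp(F)$ with a symmetric form, there is an additive function $\kappa$ of weight and parity, with values in $\mathbb Z/2$, which equals $1$ on $F$ and $0$ on $\cc+\D$ and $\G_{-2}$. If zero is not a weight of $F$, take $\kappa=\sum\mu_i$ on the weight $\sum\mu_i\ep_i$. Otherwise the form is even and skew, and the vector of weight zero is odd. Then for a vector $x$ of that weight take $\kappa=|x|+\sum\mu_i(1+\pi_i)$, where $\pi_i$ is the parity of the basis vector of weight $\ep_i$.

\begin{lm}\label{not central}
If $\G_{-2}\neq 0$, then $[\G_1, \G_{-2}]\neq 0$.
\end{lm}
\begin{proof}
Otherwise, $L_{(1)}$ kills $L/P$. The function $\kappa$ splits the $\G_0$-module $L/P$ into $F$ and a line. Lift this line to a homogeneous $z\in L$ in the generalized null space of a lift of a generic element of $\mathsf t$. Then $[P, z]\subseteq P+\Bbbk z$. If $z$ is odd, then $\cc=\pe(F)$ and zero is not a weight of $F$, so $[z, z]\in P+\Bbbk z$. Thus $P+\Bbbk z$ is a subalgebra, contrary to the maximality of $P$.
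\end{proof}

Let $\cc^{(1)}$ be the space of maps $B : F\to\cc$ with $B(u)v=B(v)u$. It is zero if $\cc$ preserves a symmetric form, since $\langle B(u)v, w\rangle$ is then symmetric in $u, v$ and skew in $v, w$. It is also zero for $\q(F)$, since $B(u)v$ is then $\D$-bilinear and $\D$ is not super-commutative. In the remaining cases it is $W_1$, $H_1$ or $HO_1$.

\begin{lm}
If $\G_1=0$, then $L\simeq\osp(F\oplus\Bbbk)$.
\end{lm}
\begin{proof}
We have $P=\G_0$, and $L/P=F$ by Lemma \ref{not central}. Suppose that $\kappa$ is defined. It gives a $\mathbb Z/2$-grading $L=P\oplus F$. By simplicity, $P=[F, F]$ is a quotient of $\Lambda^2F$. For $\gl$ and $\q$ the weights forbid this. In the other cases let $E$ be the span of $e_1, \ldots, e_n$. The weights $\ep_i+\ep_j$, $i, j\leq n$, of $\Lambda^2F$ form the even irreducible $\fsl_n$-module $\Lambda^2E$. In $\pe(F)$ the vectors of these weights are odd, and in $\osp(F)\simeq S^2F$ they form $S^2E$. This is a contradiction.

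So $\cc=\osp(F)$, and the form is symmetric. If $P$ contained the identity of $F$, then its eigenspace of eigenvalue one would be an abelian ideal of $L$. Hence $P=\cc\simeq\Lambda^2F$. The alternation $\Hom(F, \cc)\to\Hom(\Lambda^2F, F)$ has kernel $\cc^{(1)}=0$, so it is bijective. Therefore, there is a section $s : F\to L$ with $[sF, sF]\subseteq P$. For $x\in P$ the map $u\mapsto[x, su]-s(xu)$ belongs to $\cc^{(1)}$, by the Jacobi identity. So $s$ is equivariant. The bracket $\Lambda^2F\to\cc$ is nonzero and equivariant, hence unique up to a scalar.
\end{proof}

\subsection{The first component}

We regard $\G_1$ as a submodule of $F^*\otimes F^*\otimes F$. Call the weights $\ep_l-\ep_i-\ep_j$ of the elementary tensors \emph{cubic}. If $\G_1$ has one cubic weight, then it has all of them, by the symmetry under the Weyl group of $\fsl_n$.

\begin{lm}
If $\G_1\neq 0$ has no cubic weights, then $L$ belongs to one of the classical series.
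\end{lm}
\begin{proof}
By Lemma \ref{traceless}, $\G_1$ annihilates $(F\otimes F\otimes F^*)^0$. So each $B\in\G_1$ has the form
\[B(u)v=\phi(u)v+\psi(v)u+\langle u, v\rangle z,\]
where $\phi, \psi$ take values in $\D$, and $z$ is a vector. The Jacobi identity says that $B(u)v-B(v)u=[B, [u, v]]$. Hence $\phi=\psi$. It also gives $z=0$ if the form is skew and $\G_{-2}=0$. The operator $v\mapsto\phi(v)u+\langle u, v\rangle z$ has bounded rank and lies in $\cc+\D$, so it lies in $\cc$. For $\q$ this means that $\phi$ is $\D$-linear. For $\osp$ and $\pe$ it means that $\phi$ and $z$ determine each other through the form. Thus $\G_{-2}\neq 0$ exactly when there is a skew form. Moreover, all maps $B$ of the above shape form an irreducible $\fs$-module, which must coincide with $\G_1$.

Enlarge $F$ by an even line for $\gl$, by a free $\D$-module of rank one for $\q$, and by a hyperbolic plane containing an even isotropic line for $\osp$ and $\pe$. Let $X$ be the member of the classical series attached to the enlarged space, graded by the stabilizer of this line or $\D$-line. Then $X_-=\G_-$, and $X$ is transitive and generated by $X_{\pm1}$. The previous paragraph applies to $X$, so $X_1=\G_1$. By transitivity, the subalgebra of $\G$ generated by $\G_{\pm 1}$ is $X$.

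Let $C\in\G_2$. It is determined by the bilinear map $\phi(u, v)$ such that $\phi(u, -)$ corresponds to $[C, u]\in\G_1$. Let $u, w$ have bounded support, and let them be orthogonal if there is a form. Let $v$ be a multiple of $e_l$, where $u$ and $w$ avoid $l$. Apply the equality $[[C, u], v]=[[C, v], u]$ to $w$. The coefficient of $v$ gives $\phi(u, w)=0$. So $\G_2=0$ for $\gl$ and $\q$, and $\dim\G_2\leq 1$ in all cases. If $C$ spans $\G_2$ and $C'\in\G_3$, then $[C', u]=\chi(u)C$. For $u, v$ as above we get $\chi(u)[C, v]=\chi(v)[C, u]$. Since $\ad C$ is injective on the irreducible module $F$, we have $\chi=0$. Thus $\G_3=0$, and $X$ is an ideal of $\G$.

The diagonal Cartan subalgebra of $X_{\bar 0}$ lies in $\G_0$. Each of its weights on $\G_i$ is a sum of at most four roots of $X$ of total degree $i$. Since $p$ and the rank are large, a relation of bounded length between the roots holds already in the root lattice. Lift a generic element of this Cartan subalgebra to $P$. Its generalized eigenspaces, grouped by degree, form a grading of $L$ that splits the filtration. So $L\simeq\G$, and $L\simeq X$ by simplicity.
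\end{proof}

\begin{lm}
If $\G_1$ has a cubic weight, then $L$ is of Cartan type.
\end{lm}
\begin{proof}
Let $B\in\G_1$ be a nonzero vector of cubic weight. Comparing weights, we get $[B, \G_{-2}]=0$ and $B(F)\subseteq\cc$. So $B\in\cc^{(1)}$. Hence $\cc=\gl(F)$, or $\cc$ preserves a skew form. In these cases symmetrization is an equivariant projection of $T=F^*\otimes F^*\otimes F$ onto $\cc^{(1)}$. The cubic weight spaces of $\cc^{(1)}$ are one-dimensional, so $\G_1$ contains the symmetrizations of all elementary tensors. By Lemma \ref{traceless}, $\G_1$ contains $Y=\cc^{(1)}\cap T^0$, which is $S_1$, $H_1$ or $SHO_1$.

If $\cc=\gl(F)$, then $\G_1\subseteq W_1$, and $W_1/Y\simeq F^*$ is irreducible. We obtain the types $S$ and $W$.

Suppose that there is a skew form and $\G_{-2}=0$. For $B\in\G_1$, let $\phi(u)$ be the scalar part of $B(u)\in\cc\oplus\Bbbk$. Sum the equality
\[\langle B(u)v, w\rangle+\langle v, B(u)w\rangle=2\phi(u)\langle v, w\rangle\]
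over the cyclic permutations of $u, v, w$. The left-hand sides cancel, and so $\phi=0$. Thus $\G_1\subseteq\cc^{(1)}$. Since $\Delta$ identifies $HO_1/SHO_1$ with the irreducible module of linear forms, we obtain the types $H$, $HO$ and $SHO$.

Finally, let $\G_{-2}\neq 0$. Then $\G_1$ lies in the first prolongation of $\G_-$. By the same calculation, the kernel of $B\mapsto[B, \G_{-2}]$ on this prolongation is $\cc^{(1)}$. So the prolongation is $K_1$ or $KO_1$. By Lemma \ref{not central}, the projection $f+\tau v\mapsto v$ is nonzero on $\G_1$. For an even form this gives $\G_1=K_1$. For an odd form the map $f+\tau v\mapsto(\Delta f, v)$ identifies $KO_1/Y$ with the sum of two copies of an irreducible $\fs$-module. So $\G_1/Y$ is this sum or the graph of a scalar $b$, and we obtain the types $KO$ and $SKO$. This completes the proof of Theorem \ref{large rank}.
\end{proof}

\section{The classification}

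Fix an integer $d\geq 1$. Let $\mathcal L$ be a simple linearly compact complex Lie superalgebra. If $\dim\mathcal L<\infty$, choose a homogeneous basis of $\mathcal L$. Otherwise, choose a Weisfeiler filtration associated with a maximal open subalgebra, and homogeneous bases of the spaces $\gr_i\mathcal L$, $i\leq d$. We call these data a \emph{model}. Let $R\subseteq\mathbb C$ be the ring generated by the finitely many structure constants of $\mathcal L$, respectively of $\gr\mathcal L$ in degrees at most $d$.

A simple Lie superalgebra $L$ over $\Bbbk$ is a \emph{modular analogue} of the model if some ring homomorphism $R\to\Bbbk$ takes these constants to structure constants of $L$, respectively of $\gr L$ in degrees at most $d$, for a Weisfeiler filtration of $L$. For example, the superalgebras $D(2, 1; \alpha)$ are modular analogues of a single model with transcendental $\alpha$. For the complex superalgebras $\mathcal L$ we refer to \cite{kac1, kac2, leisch}.

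\begin{pr}\label{bounded}
For every $c$ there are a number $p(c)$ and finitely many models with the following property. If $p>p(c)$, then every finite-dimensional simple Lie superalgebra over $\Bbbk$ having a proper subalgebra of codimension at most $c$ is a modular analogue of one of them.
\end{pr}
\begin{proof}
Up to isomorphism there are countably many rings $R$ with such finite tables of constants. Enumerate them. If the statement fails, there are simple superalgebras $L_i$ over fields $\Bbbk_i$ of characteristic greater than $i$, with maximal subalgebras of codimension at most $c$, such that $L_i$ is not an analogue of any of the first $i$ models. Passing to algebraically closed fields of definition, we may assume that each $\Bbbk_i$ is countable. A nonprincipal ultraproduct of these fields is algebraically closed, of characteristic zero and of cardinality continuum. We identify it with $\mathbb C$.

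Choose Weisfeiler filtrations of the $L_i$. Their depths are at most $c$, and $\dim\gr_jL_i\leq c^{j+2}$ for $j\geq 0$. So the ultraproduct $L_{\infty}$ of the $L_i$ is filtered by subspaces of finite codimension. Its separated completion $\mathcal L$ is a linearly compact Lie superalgebra, and each component of $\G=\gr\mathcal L$ is the ultraproduct of the corresponding components. An open subspace of $\mathcal L$ comes from an ultraproduct of subspaces of the $L_i$. By \L o\'s's theorem, $\mathcal L$ has no nontrivial open ideals, $\mathcal L_{(0)}$ is maximal, and the filtration is a Weisfeiler filtration. If $\dim\mathcal L<\infty$, then some $\gr_jL_i$, $j\geq 0$, vanishes for almost all $i$. In this case $\mathcal L=L_{\infty}$ is simple.

Let $\dim\mathcal L=\infty$. We show that a nonzero closed ideal $J$ is open (for Lie algebras, cf. \cite{guil}). By transitivity, $J\not\subseteq\mathcal L_{(0)}$, so $J+\mathcal L_{(0)}=\mathcal L$. Hence $\gr J$ contains $\G_-$ and $[\G_-, \G]$. Again by transitivity, the graded dual of $\G$ is generated by $(\G_-)^*$ over the Noetherian ring $\mathrm U(\G_-)$. So its space of invariants is finite-dimensional, that is, $[\G_-, \G]$ has finite codimension. Therefore, $J$ is open, and $\mathcal L$ is simple.

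Choosing bases, we obtain a model. Its ring $R$ is finitely presented. So the inclusion $R\to\mathbb C$ comes from homomorphisms $R\to\Bbbk_i$ for almost all $i$, and almost all $L_i$ are modular analogues of this model. This is a contradiction.
\end{proof}

\begin{theorem}\label{main}
There are a number $p_0$ and a finite set $\mathcal M$ of models, depending only on $d$, such that the following holds. Let $L$ be a finite-dimensional simple Lie superalgebra with $L_{\bar 1}\neq 0$ over an algebraically closed field of characteristic $p>p_0$. Then at least one of the following statements is true:
\begin{enumerate}
\item $L$ is isomorphic to $\mathfrak{psl}(m|n)$, $\osp(m|2n)$, $\mathfrak{spe}(n)$ or $\mathfrak{psq}(n)$;
\item $L$ is of Cartan type $W$, $S$, $H$, $K$, $HO$, $SHO$, $KO$ or $SKO$;
\item $L$ is a modular analogue of a member of $\mathcal M$.
\end{enumerate}
\end{theorem}
\begin{proof}
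By Proposition \ref{descent} and Theorem \ref{large rank}, either (1) or (2) holds, or $L$ has a proper subalgebra whose codimension does not exceed an absolute constant $c$. In the latter case apply Proposition \ref{bounded}.
\end{proof}

\section{Applications}

Let $\mathbb G$ be an algebraic group superscheme in characteristic $p>2$, represented by a Harish-Chandra pair $(\mathsf G, \mathsf V)$. Let $\mathsf G_1$ be the Frobenius kernel of $\mathsf G$. By \cite[Theorems 12.10 and 12.11]{maszub}, the pair $(\mathsf G_1, \mathsf V)$ represents a normal group super-subscheme $\mathbb G_1$, and $\mathbb G/\mathbb G_1\simeq\mathsf G/\mathsf G_1$. We say that $\mathbb G$ has \emph{height one} if $\mathbb G=\mathbb G_1$. The same theorems, combined with \cite[II, \S 7]{DG}, show that such group superschemes are equivalent to restricted Lie superalgebras, and that normal group super-subschemes correspond to restricted ideals.

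\subsection{Simple group superschemes}

\begin{cor}
Let $p>p_0$, and let $\mathbb G$ be an algebraic group superscheme which is not purely even and has no nontrivial proper normal group super-subschemes. Then $\mathbb G$ has height one. Either it is the odd additive group $\mathsf G_a^-$, or its Lie superalgebra is the $p$-closure in $\Der L$ of a simple Lie superalgebra $L$ from Theorem \ref{main}.
\end{cor}
\begin{proof}
Since $\mathbb G_1$ is nontrivial, $\mathbb G=\mathbb G_1$, and its Lie superalgebra $\G$ has no nontrivial restricted ideals. If $\G$ is abelian, it is an odd line. Otherwise, its center is zero. The $p$-closure of a nonzero ideal $J$ is a restricted ideal, hence it equals $\G$, and $J\supseteq[\G, \G]$. So $L=[\G, \G]$ is the smallest nonzero ideal, and $\G$ is its $p$-closure. Every ideal of $L$ is then an ideal of $\G$. Thus $L$ is simple, $L_{\bar 1}=\G_{\bar 1}\neq 0$, and $\G\subseteq\Der L$.
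\end{proof}

\subsection{Solvability}

\begin{theorem}
Over any field of characteristic $p>2$, a finite-dimensional Lie superalgebra $L$ is solvable if and only if $L_{\bar 0}$ is, and an algebraic group superscheme $\mathbb G$ is solvable if and only if $\mathbb G_{ev}$ is.
\end{theorem}
\begin{proof}
Only the sufficiency needs a proof. For the first statement we may assume that the field is algebraically closed. A counterexample $L$ of least dimension is simple. As $L_{\bar 0}$ is solvable and nonzero, case (1) of Lemma \ref{dichotomy} holds. So there is a nonzero solvable irreducible $\g\subseteq\gl(U)$ spanned by the values of its skew prolongation.

Let $\mathsf a/\Bbbk$ be a minimal ideal of $\tilde\g/\Bbbk$. It is abelian. The dimension of an irreducible module over a solvable Lie algebra is a power of $p$ (see \cite[Section 5.8]{strfar}). So $\dim\mathsf a/\Bbbk$ is odd, and the commutator form on $\mathsf a/\Bbbk$ is degenerate. By minimality, it is zero. Thus $\mathsf a$ generates a commutative subalgebra $O\neq\Bbbk$ normalized by $\g$. By Lemma \ref{imprimitive}, $\g$ is not solvable, which is a contradiction.

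If $\mathbb G_{ev}$ is solvable, then so are $\mathbb G/\mathbb G_1$ and the Lie algebra of $\mathbb G_{ev}$. By the first statement, the Lie superalgebra of $\mathbb G_1$ is solvable. The $p$-closures of the terms of its derived series are restricted ideals with abelian quotients. They give a normal series of $\mathbb G_1$ with commutative factors.
\end{proof}

\end{document}
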